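\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\Ak}{\mathcal A}
\newcommand{\Bk}{\mathcal B}
\newcommand{\Ck}{\mathcal C}
\newcommand{\Dk}{\mathcal D}
\newcommand{\Ek}{\mathcal E}
\newcommand{\Pk}{\mathcal P}
\newcommand{\Zk}{\mathcal Z}
\newcommand{\bG}{\mathbf G}
\newcommand{\bi}{\mathbf i}
\newcommand{\bj}{\mathbf j}
\newcommand{\bu}{\mathbf u}
\newcommand{\Lam}{\Lambda}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\intr}{\operatorname{int}}
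\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\setminus}{\smallsetminus}

\title[Diophantine property of matrices without positivity]
{Diophantine property of matrices without positivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that for almost every $m$-tuple in a real semisimple group $G$, every nontrivial word of length $n$ in the matrices and their inverses is at distance at least $\exp(-Cn^{2-1/(N+1)})$ from the identity, where $N=(m-1)\dim G$. For pairs in $SU(2)$, $SO(3)$ or $SL_2(\R)$ the exponent is $7/4$. This improves on the exponent $2$ of Kaloshin and Rodnianski. We then extend the exponential separation of positive words, proved by Solomyak and Takahashi for tuples preserving a simplicial cone, to the principal component of the set of dominated tuples of any index. This includes all uniformly hyperbolic tuples in $SL_2(\R)$. In both results the exceptional set has Hausdorff codimension at least one.
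\end{abstract}
\maketitle

\section{Introduction and main results}

\subsection{Diophantine property of matrices}
This paper is about how close two long products of generic matrices can be. Fix $m\ge2$, let $\Lam=\{1,\ldots,m\}$, and let $\Ak=(A_i)_{i\in\Lam}$ be a tuple of invertible matrices. For $\bi\in\Lam^n$ put $A_\bi=A_{i_1}\cdots A_{i_n}$. For an element $w$ of the free group $F_m$, denote by $|w|$ its length and by $w(\Ak)$ its value at $\Ak$. Matrices carry the operator norm.

\begin{dfn}
The tuple $\Ak$ is {\em strongly Diophantine} if for some $c>0$,
\[
\|A_\bi-A_\bj\|>c^n\quad\text{for all $n\ge1$ and all distinct }\bi,\bj\in\Lam^n.
\]
It is {\em Diophantine of order $\alpha\ge1$} if for some $C>0$,
\[
\|w(\Ak)-I\|\ge\exp(-C|w|^{\alpha})\quad\text{for all }w\in F_m\setminus\{1\}.
\]
\end{dfn}

The first notion, taken from \cite{ST}, involves only positive words, whereas the second allows inverses. Taking $w(\Ak)=A_\bj^{-1}A_\bi$, we see that order $\alpha$ implies $\|A_\bi-A_\bj\|\ge\exp(-C'n^\alpha)$ for distinct $\bi,\bj\in\Lam^n$.

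Gamburd, Jakobson, and Sarnak \cite{GJS} conjectured that almost every tuple in $SU(2)$ is Diophantine of order $1$. The same is expected in all semisimple groups, see \cite{ABRS}. There are two kinds of results in this direction. Kaloshin and Rodnianski \cite{KR} obtained order $2$ for almost every pair in $SO(3)$, also with $I$ replaced by any fixed target, and their method applies to other semisimple groups \cite{ABRS}. To our knowledge, the exponent $2$ has not been lowered since. Solomyak and Takahashi \cite[Theorem 1.2]{ST} obtained an exponential bound, for positive words and under a positivity assumption: almost every tuple in $GL_d(\R)$ or $SL_d(\R)$ which strictly preserves a simplicial cone is strongly Diophantine. For related results see Breuillard \cite{Br}, on a weak Diophantine property, and Varj\'u \cite{Va}, on the affine group.

We improve both \cite{KR} and \cite{ST}. By a {\em real semisimple group} we mean $G=\bG\cap GL_d(\R)$, where $\bG\subset GL_d(\C)$ is a connected semisimple algebraic group of positive dimension, defined over $\R$. A subset of a manifold $Y$ has {\em codimension at least one} if its Hausdorff dimension is at most $\dim Y-1$. Such a set has measure zero.

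\begin{thm}\label{thm-main}
Let $m\ge 2$.

{\rm (i)} Let $G$ be a real semisimple group and $N=(m-1)\dim G$. Every $\Ak\in G^m$ outside a set of codimension at least one is Diophantine of order
\[
2-\frac1{N+1}.
\]

{\rm (ii)} The same holds for $G=GL_d(\R)$, $d\ge2$, with $N=(m-1)(d^2-1)$.
\end{thm}

\begin{rem}{\em
1. No cone is assumed, compact groups are allowed, and the words may contain inverses. For pairs in $SU(2)$, $SO(3)$ and $SL_2(\R)$ the order is $7/4$.

2. The bound on the codimension is sharp. In $SU(2)^m$ and $SL_2(\R)^m$ the relation $A_1^4=I$ holds on the hypersurface $\tr A_1=0$.

3. We do not prove the conjecture of \cite{GJS}. Theorem~\ref{thm-poly}(ii) below shows that a further improvement of the exponent must use more about words than the number, degrees and heights of the associated polynomials.
}\end{rem}

Theorem~\ref{thm-main} is deduced from the following statement. It extends to transcendence degree $N$ the fact that matrices with algebraic entries satisfy an exponential bound \cite[Proposition 4.3]{GJS}.

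\begin{thm}\label{thm-field}
For every $N\ge1$ there is a set $\Ek_N\subset\R^N$ of codimension at least one with the following property. Let $\theta\in\R^N\setminus\Ek_N$, let $d,m$ be arbitrary, and let $\Ak\in GL_d(\C)^m$ have entries algebraic over $\Q(\theta)$. Then there is $C>0$ such that, for all $w\in F_m$, each entry of $w(\Ak)-I$, as well as its trace, is either zero or at least $\exp(-C|w|^{2-1/(N+1)})$ in absolute value.
\end{thm}

\subsection{Dominated tuples}
For positive words we reach the exponential bound on a much larger set than that of \cite{ST}. Let $1\le k<d$ and $W=\bigwedge^k\C^d$. A {\em complex cone} is a closed set $\Ck\subset W$ with nonempty interior, which is invariant under complex scalars and meets some linear hyperplane only at $0$. The next definition is a complex version of the multicone criterion of Bochi and Gourmelon \cite{BG}. Note that singular matrices are allowed.

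\begin{dfn}
A tuple $\Ak\in M_d(\C)^m$ is {\em $k$-dominated} if there is a complex cone $\Ck$ such that $(\wedge^kA_i)(\Ck\setminus\{0\})\subset\intr\Ck$ for all $i\in\Lam$. These tuples form an open set $\Dk_k$. Its {\em principal component} $\Dk_k^0$ is the connected component of $(p_k,\ldots,p_k)$, where $p_k=\diag(I_k,0)$.
\end{dfn}

\begin{thm}\label{thm-dom}
Let $G=GL_d(\R)$ or $SL_d(\R)$, $m\ge 2$, and $1\le k<d$. Every $\Ak\in G^m\cap\Dk_k^0$ outside a subset of $G^m$ of codimension at least one is strongly Diophantine.
\end{thm}

\begin{prop}\label{prop-ex}
The tuple $\Ak$ belongs to $\Dk_k^0$ in each of the following cases.

{\rm (i)} $k=1$, the $A_i$ are real, and $A_i(\Sigma\setminus\{0\})\subset\intr\Sigma$ for all $i$, where $\Sigma\subset\R^d$ is a closed convex cone with nonempty interior containing no line.

{\rm (ii)} There is a Hermitian form $q$ of signature $(k,d-k)$ such that $q(A_iv)>0$ for all $i$ and all $v\ne0$ with $q(v)\ge0$.

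{\rm (iii)} $k=1$, and $\Ak\in SL_2(\R)^m$ has a strictly invariant multicone. That is, there is a nonempty proper open set $U\subset\RP^1$, a finite union of intervals with disjoint closures, such that $A_i\overline U\subset U$ for all $i$.
\end{prop}

By (i), Theorem~\ref{thm-dom} contains \cite[Theorem 1.2]{ST}, and it replaces ``measure zero'' there by ``codimension at least one''. Condition (iii) is equivalent to uniform hyperbolicity, and the multicone may need arbitrarily many components \cite{ABY}. We do not know whether Theorem~\ref{thm-dom} holds on the other components of $\Dk_k$, if there are any.

For $\Ak$ as in (iii), let $K_\Ak\subset\RP^1$ be the attractor of the induced iterated function system, and let $s_\Ak$ be the critical exponent of the series $\sum_n\sum_{\bi\in\Lam^n}\|A_\bi\|^{-t}$. By \cite[Theorem 1.7]{ST}, if $\Ak$ is strongly Diophantine and $K_\Ak$ is not a point, then $\dim_HK_\Ak=\min\{1,s_\Ak/2\}$. If $K_\Ak$ is a point, then $A_1,A_2$ have a common eigenvector, which confines $\Ak$ to a proper algebraic subset. We obtain the following.

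\begin{cor}
The formula $\dim_HK_\Ak=\min\{1,s_\Ak/2\}$ holds for all uniformly hyperbolic $\Ak\in SL_2(\R)^m$ outside a set of codimension at least one.
\end{cor}

\subsection{Small values of integer polynomials}
For $P\in\Z[X]=\Z[X_1,\ldots,X_N]$, let $L(P)$ be the sum of the absolute values of the coefficients. Define the {\em size} of $P$ by
\[
t(P)=\max\{1,\deg P,\log L(P)\},
\]
so that $t(PQ)\le t(P)+t(Q)$. Let $\Zk(t)$ be the set of nonzero $P\in\Z[X]$ of size at most $t$. The main step towards Theorem~\ref{thm-main} is the next result.

\begin{thm}\label{thm-poly}
Let $N\ge1$.

{\rm (i)} Let $a\ge1$, and let $\Pk_n\subset\Zk(an)$ satisfy $\#\Pk_n\le e^{an}$ for $n\ge1$. For every $x\in\R^N$ outside a set of codimension at least one there is $C>0$ such that
\[
|P(x)|\ge\exp\bigl(-Cn^{2-1/(N+1)}\bigr)\quad\text{for all }P\in\Pk_n,\ n\ge1.
\]

{\rm (ii)} The exponent is optimal: there are such families $\Pk_n$ and $c>0$ for which $\min_{P\in\Pk_n}|P(x)|\le\exp(-cn^{2-1/(N+1)})$ for every $x\in\R^N$ and all $n\ge n_0(x)$.
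\end{thm}

Here is an outline of the proof of (i). A generic point $x$ stays at distance $e^{-O(n)}$ from the zeros of all $P\in\Pk_n$. As $P$ has degree $O(n)$, this by itself only leads to the exponent $2$. We construct a point $y$, so close to $x$ that $P(y)$ and $P(x)$ are comparable, whose coordinates are algebraic integers with bounded conjugates generating a field of degree $O(n^{N/(N+1)})$. Liouville's inequality at $y$ then gives the result.

The closest earlier results are those of Amoroso \cite{Am1} and Mikhailov \cite{Mi}, who proved that $|P(x)|\ge\exp(-Ct(P)^{N+1})$ for all nonzero $P\in\Z[X]$ at almost every $x$ in $\C^N$ and $\R^N$, respectively. Values of integer polynomials are compared with the distance to their zeros in \cite{Am2}. The use of algebraic approximations together with Liouville's inequality follows Roy and Waldschmidt \cite{RW} and Philippon \cite{Ph}. The idea of producing algebraic integers near $x$ from an inhomogeneous approximation goes back to Davenport and Schmidt \cite{DS}. Our argument is elementary and does not rely on these papers.

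\subsection{Structure of the paper}
Theorem~\ref{thm-poly} is proved in Section 2, and Theorems~\ref{thm-field} and \ref{thm-main} in Section 3. Section 4 contains the proof of Theorem~\ref{thm-dom}, and the Appendix that of Proposition~\ref{prop-ex}. Constants may depend on the point or tuple under consideration, but never on the words, the polynomials, or the parameters $n,t,S$.

\section{Small values of polynomials at typical points}

We write $|z|$ for the maximum norm on $\C^N$ and use multi-index notation.

\subsection{Regular points}

\begin{dfn}
Let $P\in\C[X]$ be nonzero and $0<\rho\le1$. A point $x\in\R^N$ is {\em $\rho$-regular} for $P$ if
\[
|\partial_i\partial^\beta P(x)|\le\rho^{-1}|\partial^\beta P(x)|\quad\text{for all $\beta$ and all }1\le i\le N.
\]
\end{dfn}

\begin{lem}\label{lem-reg}
If $x$ is $\rho$-regular for $P$, then $P(x)\ne0$. Moreover, for $z\in\C^N$ with $|z-x|\le\rho/(4N)$ and all $\beta$,
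\begin{equation}\label{eq-reg}
|\partial^\beta P(z)-\partial^\beta P(x)|\le\tfrac12|\partial^\beta P(x)|.
\end{equation}
In particular, if such a $z$ is real, it is $(\rho/3)$-regular for $P$.
\end{lem}

\begin{proof}
By induction, $|\partial^{\beta+\gamma}P(x)|\le\rho^{-|\gamma|}|\partial^\beta P(x)|$ for all $\gamma$. So $P(x)=0$ would force $P\equiv0$. By Taylor's formula, the left side of \eqref{eq-reg} is at most $(e^{N|z-x|/\rho}-1)|\partial^\beta P(x)|$, and $e^{1/4}-1<1/2$. Finally, \eqref{eq-reg} gives
\[
|\partial_i\partial^\beta P(z)|\le\tfrac32\rho^{-1}|\partial^\beta P(x)|\le3\rho^{-1}|\partial^\beta P(z)|.\qedhere
\]
\end{proof}

\begin{lem}\label{lem-cover}
For $n\ge1$, let $\Pk_n$ be a set of at most $e^{an}$ nonzero polynomials in $\C[X]$ of degree at most $an$. For every $x\in\R^N$ outside a set of codimension at least one there is $K\ge1$ such that $x$ is $e^{-Kn}$-regular for all $P\in\Pk_n$, $n\ge1$.
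\end{lem}

\begin{proof}
Let $Y(P,\rho)\subset\R^N$ be the set of points which are not $\rho$-regular for $P$, and let $\delta=\deg P$. Fix $r\ge1$. The restriction of $\partial^\beta P$ to a line parallel to the $i$-th axis is a polynomial $p$ in one variable. If $|p'(s)|>\rho^{-1}|p(s)|$, then $p\not\equiv0$. Since $p'(s)/p(s)=\sum_j(s-s_j)^{-1}$, the point $s$ lies within $\delta\rho$ of one of the roots $s_j$. Such $s$ form a set of length at most $2\delta^2\rho$. Integrating over the lines and summing over $i$ and $\beta$, we get
\[
\operatorname{vol}\bigl(Y(P,\rho)\cap[-r-1,r+1]^N\bigr)\le C_{N,r}(\delta+1)^{N+2}\rho.
\]
By Lemma~\ref{lem-reg}, the cube of radius $\rho/(4N)$ about any point of $Y(P,\rho/3)$ lies in $Y(P,\rho)$. Taking a maximal $(\rho/N)$-separated subset, we see that $Y(P,\rho/3)\cap[-r,r]^N$ is covered by $C'_{N,r}(\delta+1)^{N+2}\rho^{1-N}$ cubes of radius $\rho$.

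For an integer $K\ge2$, let $E_K$ be the set of points which lie in $\bigcup_{P\in\Pk_n}Y(P,e^{-Kn})$ for infinitely many $n$. If $s>N-1$ and $K(s-N+1)>a$, then
\[
\sum_ne^{an}(an+1)^{N+2}e^{-Kn(s-N+1)}<\infty,
\]
so $E_K$ has zero $s$-dimensional Hausdorff measure. Hence $\dim_H\bigcap_KE_K\le N-1$.

Add to this intersection the real zero sets of all the derivatives $\partial^\beta P\not\equiv0$, with $P\in\bigcup_n\Pk_n$. These are countably many sets of dimension at most $N-1$. At any remaining point some $K$ works for all but finitely many $n$, and a larger $K$ works for all $n$.
\end{proof}

\begin{dfn}
A point $x\in\R^N$ is {\em typical} if there is $K\ge1$ such that $x$ is $\exp(-Kt^{N+1})$-regular for all $Q\in\Zk(t)$ and all integers $t\ge1$.
\end{dfn}

For $t\ge1$ we have
\begin{equation}\label{eq-count}
\#\Zk(t)\le(2e^t+1)^{(t+1)^N}\le\exp(2^{N+1}t^{N+1}).
\end{equation}
Thus Lemma~\ref{lem-cover} applies to $\Pk_n=\Zk(n^{1/(N+1)})$. It shows that the non-typical points form a set of codimension at least one.

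\subsection{Polynomials with a prescribed value}
We start with Dirichlet's box principle. Put $c_N=1/(3\cdot N!)$.

\begin{lem}\label{lem-box}
For every $x\in\R^N$ there is an integer $t_0\ge1$ such that, for each integer $t\ge t_0$, some $Q\in\Zk(t)$ satisfies $|Q(x)|\le\exp(-c_Nt^{N+1})$.
\end{lem}

\begin{proof}
There are at least $\exp(t^{N+1}/(2\cdot N!))$ polynomials of degree at most $t$ with integer coefficients in $[0,e^{t/2}]$. Their values at $x$ lie in an interval of length $e^{O(t)}$. Let $Q$ be the difference of two of them with the closest values. For large $t$ it satisfies the required bound, and $L(Q)\le(t+1)^Ne^{t/2}\le e^t$.
\end{proof}

At a typical point, every target can be approximated with comparable accuracy.

\begin{lem}\label{lem-target}
Let $x$ be typical. There is $C\ge1$ such that for all $S\ge1$ and $\xi\in[0,1]$ there is $R\in\Z[X]$ with
\[
t(R)\le CS^{1/(N+1)}\quad\text{and}\quad|R(x)-\xi|\le e^{-S}.
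\]
\end{lem}

\begin{proof}
Let $K$ be the constant in the definition of a typical point, and put $K'=K+c_N$.

\smallskip
{\em Step 1. For every integer $t\ge t_0$ there is $V_t\in\Zk(2t)$ with}
\begin{equation}\label{eq-V}
c_Nt^{N+1}\le-\log|V_t(x)|\le K't^{N+1}.
\end{equation}
Take $Q$ from Lemma~\ref{lem-box}, and let $X^\alpha$ be a monomial of maximal total degree occurring in $Q$. Choose multi-indices $0=\beta_0,\beta_1,\ldots,\beta_r=\alpha$, each obtained from the previous one by adding a unit vector. Put $Q_j=\partial^{\beta_j}Q/\beta_j!$. These are nonzero integer polynomials with $L(Q_j)\le2^tL(Q)$, so $Q_j\in\Zk(2t)$. By regularity,
\[
|Q_{j+1}(x)|\le\exp(Kt^{N+1})|Q_j(x)|.
\]
Now $|Q_0(x)|\le\exp(-c_Nt^{N+1})$, whereas $Q_r$ is a nonzero integer. Hence the last $Q_j$ with $|Q_j(x)|\le\exp(-c_Nt^{N+1})$ satisfies \eqref{eq-V}.

\smallskip
{\em Step 2. Put $b=K't_0^{N+1}$. For every $\sigma\ge0$ there is $U_\sigma\in\Z[X]$ with}
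\begin{equation}\label{eq-U}
e^{-\sigma}\le|U_\sigma(x)|\le e^{b-\sigma},\qquad t(U_\sigma)\le C(1+\sigma)^{1/(N+1)}.
\end{equation}
Set $\sigma_0=\sigma$. As long as $\sigma_j\ge b$, define
\[
\tau_j=\lfloor(\sigma_j/K')^{1/(N+1)}\rfloor\ge t_0,\qquad\sigma_{j+1}=\sigma_j+\log|V_{\tau_j}(x)|.
\]
By \eqref{eq-V}, we have $0\le\sigma_{j+1}\le(1-\kappa)\sigma_j$, where $\kappa=c_N/(2^{N+1}K')$. So the process stops, at some $\sigma_J\in[0,b)$. The product $U_\sigma=\prod_{j<J}V_{\tau_j}$ satisfies $|U_\sigma(x)|=e^{\sigma_J-\sigma}$. Its size is at most
\[
1+2\sum_{j<J}\tau_j\le1+2\sigma^{1/(N+1)}\sum_{j\ge0}(1-\kappa)^{j/(N+1)},
\]
which proves \eqref{eq-U}.

\smallskip
{\em Step 3.} We expand $\xi$ greedily in the numbers $U_j(x)$, $j=0,1,2,\ldots$. Put $\xi_0=\xi$. Given $\xi_j$ with $|\xi_j|\le e^{b+1-j}$, let $a_j$ be $\xi_j/U_j(x)$ rounded towards zero, and put $\xi_{j+1}=\xi_j-a_jU_j(x)$. By \eqref{eq-U},
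\[
|a_j|\le e^{b+1},\qquad|\xi_{j+1}|\le|U_j(x)|\le e^{b+1-(j+1)}.
\]
Let $J=\lceil S+b+1\rceil$ and $R=\sum_{j<J}a_jU_j$. Then $|R(x)-\xi|=|\xi_J|\le e^{-S}$, and
\[
t(R)\le\log J+b+1+\max_{j<J}t(U_j)=O(S^{1/(N+1)}).\qedhere
\]
\end{proof}

\subsection{Approximation by algebraic points}

\begin{prop}\label{prop-approx}
Let $x$ be typical. There is $C\ge1$ such that for every $S\ge1$ there is $y\in\R^N$ with the following properties:

{\rm (i)} $|y-x|\le e^{-S}$;

{\rm (ii)} the coordinates of $y$ are algebraic integers, and $[\Q(y):\Q]\le CS^{N/(N+1)}$;

{\rm (iii)} all conjugates of these coordinates have absolute value at most $C$.
\end{prop}

\begin{proof}
Let $\delta=\lceil C_0S^{1/(N+1)}\rceil$, where $C_0$ is the constant of Lemma~\ref{lem-target}. There is $C_1>0$, depending only on $x$, such that for each $i$ and each $R$ with $t(R)\le\delta$, the polynomial $X_i^{2\delta}-R$ is $e^{C_1\delta}$-Lipschitz on the cube $\{z\in\R^N:|z-x|\le1\}$. Indeed, the Lipschitz constant is at most $2\delta(1+e^\delta)(|x|+1)^{2\delta}$. Put $M=\lceil2e^{C_1\delta}\rceil$ and write
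\[
x_i^{2\delta}+Mx_i=a_i+\xi_i,\qquad a_i\in\Z,\quad\xi_i\in[0,1).
\]
By Lemma~\ref{lem-target} there are $R_i\in\Z[X]$ with $t(R_i)\le\delta$ and $|R_i(x)-\xi_i|\le e^{-S}$. Consider the map
\[
z\mapsto\Bigl(\frac{a_i+R_i(z)-z_i^{2\delta}}{M}\Bigr)_{1\le i\le N}.
\]
It is $\frac12$-Lipschitz on the above cube, and it moves $x$ by at most $e^{-S}/M\le e^{-S}/2$. So it maps the cube of radius $e^{-S}$ about $x$ into itself, and has a fixed point $y$ there. This gives (i). Moreover,
\begin{equation}\label{eq-system}
y_i^{2\delta}=H_i(y),\qquad\text{where}\quad H_i=a_i+R_i-MX_i\in\Z[X].
\end{equation}
Note that $\deg H_i\le\delta$ and $L(H_i)\le e^{C_2\delta}$, with $C_2>0$ depending only on $x$.

By \eqref{eq-system}, a monomial in $y$ with some exponent at least $2\delta$ is an integer combination of monomials of smaller total degree. Hence the additive group of $\Z[y]$ is generated by the $(2\delta)^N$ monomials with all exponents less than $2\delta$. This proves (ii).

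Every conjugate $y'$ of the point $y$ also solves \eqref{eq-system}. If $|y'|\ge1$, we use the equation for the largest coordinate and get $|y'|^{2\delta}\le e^{C_2\delta}|y'|^\delta$. Thus $|y'|\le e^{C_2}$, which proves (iii).
\end{proof}

\subsection{Proof of Theorem~\ref{thm-poly}}

\begin{prop}\label{prop-lower}
Let $x$ be typical. There is $C>0$ such that, if $S\ge1$ and $x$ is $e^{-S}$-regular for a nonzero $P\in\Z[X]$, then
\[
|P(x)|\ge\exp\bigl(-C\,t(P)\,S^{N/(N+1)}\bigr).
\]
\end{prop}

\begin{proof}
Apply Proposition~\ref{prop-approx} with $S+\log(4N)$ in place of $S$, and denote its constant by $C_0$. By Lemma~\ref{lem-reg}, we have $0<|P(y)|\le\frac32|P(x)|$. So $P(y)$ is a nonzero algebraic integer, and its norm from $\Q(y)$ to $\Q$ is at least $1$ in absolute value. Each conjugate of $P(y)$ is bounded by $L(P)C_0^{\deg P}\le(eC_0)^{t(P)}$. Therefore
\[
1\le|P(y)|\,(eC_0)^{t(P)[\Q(y):\Q]},
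\]
and the claim follows from Proposition~\ref{prop-approx}(ii).
\end{proof}

Taking $S=K\lceil t(P)\rceil^{N+1}$ here recovers the theorem of Mikhailov quoted above.

\begin{proof}[Proof of Theorem~\ref{thm-poly}]
(i) By Lemma~\ref{lem-cover}, every $x$ outside a set of codimension at least one is typical and, for some $K\ge 1$, is $e^{-Kn}$-regular for all $P\in\Pk_n$, $n\ge1$. Apply Proposition~\ref{prop-lower} with $S=Kn$ and $t(P)\le an$.

(ii) Let $t=\lfloor n^{1/(N+1)}\rfloor$, $j=\lfloor n/t\rfloor$, and $\Pk_n=\{Q^j:Q\in\Zk(t)\}$. Then $\Pk_n\subset\Zk(n)$, and $\#\Pk_n\le\exp(2^{N+1}n)$ by \eqref{eq-count}. For large $n$, Lemma~\ref{lem-box} gives $Q\in\Zk(t)$ with $|Q^j(x)|\le\exp(-c_Njt^{N+1})$. It remains to note that
\[
jt^{N+1}\ge nt^N/2\ge2^{-N-1}n^{2-1/(N+1)}.\qedhere
\]
\end{proof}

\section{Diophantine property in semisimple groups}

\subsection{Proof of Theorem~\ref{thm-field}}
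Let $\Omega$ be an algebraic closure of $\Q(X)=\Q(X_1,\ldots,X_N)$. Fix $d,m$ and a tuple $\Bk=(B_i)\in GL_d(\Omega)^m$. Its entries generate an extension $\mathbb K$ of $\Q(X)$, of finite degree $\ell$. Choose a basis of $\mathbb K$ over $\Q(X)$, and let $\lambda(f)\in M_\ell(\Q(X))$ be the matrix of multiplication by $f\in\mathbb K$. Choose a nonzero $q\in\Z[X]$ such that $q\lambda(b)\in M_\ell(\Z[X])$ for every entry $b$ of every $B_i^{\pm1}$.

Let $|w|=n\ge1$, and let $f\ne0$ be an entry or the trace of $w(\Bk)-I$. Each entry of $w(\Bk)$ is a sum of $d^{n-1}$ products of $n$ entries of the $B_i^{\pm1}$. Since $\lambda$ is a ring homomorphism, the entries of $q^n\lambda(f)$ are integer polynomials of size $O(n)$. Hence
\[
P_{f,n}=\det\bigl(q^n\lambda(f)\bigr)=q^{n\ell}\,\mathrm{N}_{\mathbb K/\Q(X)}(f)
\]
is a nonzero integer polynomial of size $O(n)$. For given $n$ there are at most $(d^2+1)(2m)^n$ such polynomials. Theorem~\ref{thm-poly}(i) applies to these families, and yields an exceptional set $\Ek(\Bk)\subset\R^N$.

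Let $\Ek_N$ be the union of the sets $\Ek(\Bk)$, over all $d,m,\Bk$, and of the zero sets of all nonzero integer polynomials. As $\Omega$ is countable, $\Ek_N$ has codimension at least one.

Now let $\theta\notin\Ek_N$, and let $\Ak$ be as in the theorem. The coordinates of $\theta$ are algebraically independent. So $X\mapsto\theta$ extends to an isomorphism $\iota$ of $\Omega$ onto the algebraic closure of $\Q(\theta)$ in $\C$, and $\Ak=\iota(\Bk)$ for some $\Bk$. In the above notation,
\[
P_{f,n}(\theta)=q(\theta)^{n\ell}\prod_\sigma\sigma(f),
\]
where $\sigma$ runs over the $\ell$ embeddings $\mathbb K\to\C$ sending $X$ to $\theta$. One of them is $\iota$. Each $\sigma(f)$ is an entry or the trace of $w(\sigma(\Bk))-I$, so $|\sigma(f)|\le e^{Cn}$. It follows that
\[
|\iota(f)|\ge e^{-C'n}|P_{f,n}(\theta)|\ge\exp\bigl(-C''n^{2-1/(N+1)}\bigr),
\]
as required. \qed

\subsection{Trace functions}
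Let $G\subset\bG$ be as in Theorem~\ref{thm-main}(i). For $w\in F_m$, let $\tau_w(\Ak)=\tr w(\Ak)$. This is a regular function on the irreducible variety $\bG^m$, and it is real on $G^m$. The next lemma collects standard facts.

\begin{lem}\label{lem-trace}
{\rm (i)} If $w\ne1$, then $\tau_w\not\equiv d$.

{\rm (ii)} There are $w_1,\ldots,w_{N'}$, with $1\le N'\le(m-1)\dim G$, such that every $\tau_w$ is algebraic over $\Q(\tau_{w_1},\ldots,\tau_{w_{N'}})$, and the map
\[
\theta=(\tau_{w_1},\ldots,\tau_{w_{N'}}):\bG^m\to\C^{N'}
\]
is a submersion outside a proper algebraic subset.
\end{lem}

\begin{proof}
(i) The group $\bG$ contains a copy of $SU(2)$ or $SO(3)$, and this copy contains a free group of rank $m$. In a compact group of $d\times d$ matrices, only the identity has trace $d$.

(ii) Choose among the $\tau_w$ a transcendence basis of the field they generate over $\Q$. It is nonempty, by (i) and since $\tau_w(I,\ldots,I)=d$. Complex semisimple groups and their finite-dimensional representations are defined over $\overline\Q$. Thus, after a conjugation in $GL_d(\C)$, which does not affect traces, both $\bG$ and the $\tau_w$ are defined over $\overline\Q$. Hence the basis remains algebraically independent over $\C$. So $\theta$ is dominant, and $d\theta$ has rank $N'$ on a nonempty Zariski open set.

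The Lie algebra of $\bG$ is generated by two elements \cite{Ku}. Exponentiating small multiples of them, we get a pair with finite centralizer in $\bG$. Consequently, on a nonempty Zariski open subset of $\bG^m$, the orbits of simultaneous conjugation have dimension $\dim\bG=\dim G$. Since $\theta$ is constant on orbits, $N'\le(m-1)\dim G$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm-main}}
(i) Nonempty open subsets of $G^m$ are Zariski dense in $\bG^m$. Hence a proper algebraic subset of $\bG^m$ meets $G^m$ in a set of codimension at least one. Remove from $G^m$ the critical set of $\theta$, the sets $\{\tau_w=d\}$ for $w\ne1$, and the set $\theta^{-1}(\Ek_{N'})$. Away from its critical set, $\theta:G^m\to\R^{N'}$ is locally a coordinate projection. By Lemma~\ref{lem-trace}, we have therefore removed a set of codimension at least one.

Let $\Ak$ be one of the remaining tuples, and let $\mathbb F$ be the algebraic closure of $\Q(\theta(\Ak))$ in $\C$. Each $\tau_w$ satisfies a nontrivial polynomial equation with coefficients in $\Q[\theta]$. The equation remains nontrivial at $\Ak$, because the coordinates of $\theta(\Ak)$ are algebraically independent. Thus $\tau_w(\Ak)\in\mathbb F$ for all $w$.

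Consider the equations
\[
\tr w(\Bk)=\tau_w(\Ak),\qquad w\in F_m,
\]
in the unknown $\Bk\in (GL_d)^m$. They are defined over $\mathbb F$ and have the complex solution $\Ak$. By the Nullstellensatz they have a solution $\Bk\in GL_d(\mathbb F)^m$. For $w\ne1$, the number $\tr w(\Bk)-d=\tau_w(\Ak)-d$ is nonzero. Theorem~\ref{thm-field}, applied to $\Bk$, now gives
\[
d\,\|w(\Ak)-I\|\ge|\tr w(\Bk)-d|\ge\exp\bigl(-C|w|^{2-1/(N'+1)}\bigr).
\]
Since $N'\le N$, this proves (i).

(ii) The adjoint representation is a submersion from $GL_d(\R)$ to the real semisimple group $PGL_d(\R)$, of dimension $d^2-1$. Also, $\|\operatorname{Ad}g-I\|\le C\|g-I\|$ whenever $\|g-I\|\le1/2$. So (ii) follows from (i) for $PGL_d(\R)$. \qed

\section{Diophantine property of dominated tuples}

The compactness argument in this section is modelled on the higher-order transversality of Hochman \cite[Section 5.4]{Ho}, as adapted in \cite{ST}. There, non-degeneracy is checked along a line in the space of positive tuples. Here we use analytic continuation through complex and singular matrices.

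\subsection{A normal family}
For $z=(z_i)\in M_d(\C)^m$ and a nonempty word $\bi\in\Lam^n$, put
\[
B_\bi(z)=\wedge^k(z_{i_1}\cdots z_{i_n})\in\End W.
\]

\begin{lem}\label{lem-normal}
Every point of $\Dk_k$ has a neighborhood $U$ for which there are $\xi\in W$, $\eta\in W^*$ and $C>0$ such that the polynomials $h_\bi(z)=\eta(B_\bi(z)\xi)$ satisfy
\[
0<\|B_\bi(z)\|\le C|h_\bi(z)|\quad\text{for all $z\in U$ and all }\bi.
\]
\end{lem}

\begin{proof}
By compactness, one complex cone $\Ck$ serves for all $z$ in a neighborhood $U$. Choose $\eta$ without zeros on $\Ck\setminus\{0\}$. Then $\|v\|\le C_1|\eta(v)|$ on $\Ck$. Choose an open ball in $\Ck\setminus\{0\}$, with center $\xi$ and radius $r$, and let $T=B_\bi(z)$. The form $\eta\circ T$ has no zero in this ball, so $|\eta(Tv)|<|\eta(T\xi)|$ whenever $\|v\|<r$. For such $v$ we get $\|T(\xi+v)\|\le2C_1|\eta(T\xi)|$, and hence $\|Tv\|\le4C_1|\eta(T\xi)|$.
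\end{proof}

Thus $\Phi_\bi(z)=[B_\bi(z)]$ defines a holomorphic map $\Dk_k\to\mathbb P(\End W)$. On $U$, the lifts $B_\bi/h_\bi$ of these maps take values in a fixed compact subset of the affine chart $\{T:\eta(T\xi)=1\}$. By Montel's theorem and a diagonal argument, every sequence of maps $\Phi_\bi$ has a subsequence converging locally uniformly on $\Dk_k$.

\begin{lem}\label{lem-nondeg}
Let $\bi^{(\nu)}$ and $\bj^{(\nu)}$ be words with different first letters, for each $\nu$. Suppose that $\Phi_{\bi^{(\nu)}}\to\Phi$ and $\Phi_{\bj^{(\nu)}}\to\Psi$ locally uniformly on $\Dk_k^0$. Then $\Phi$ and $\Psi$ do not coincide on any nonempty open subset of $\Dk_k^0$.
\end{lem}

\begin{proof}
Choose $g_1,\ldots,g_m\in GL_d(\C)$ close to $I$, such that the $k$-planes $E_i=g_ip_k\C^d$ are distinct. Then $z^*=(g_1p_k,\ldots,g_mp_k)\in\Dk_k^0$. The image of the nonzero operator $B_\bi(z^*)$ is the line $\bigwedge^kE_{i_1}$. Passing to a subsequence along which both first letters are constant, we see that $\Phi(z^*)\ne\Psi(z^*)$. Since $\Dk_k^0$ is connected, the identity theorem completes the proof.
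\end{proof}

\subsection{Transversality}
Let $U\subset\Dk_k^0$ be a polydisc as in Lemma~\ref{lem-normal}, and let $U'\subset U$ be compact. Define
\[
\Delta_{\bi,\bj}=\frac{B_\bi}{h_\bi}-\frac{B_\bj}{h_\bj}=\frac{h_\bj B_\bi-h_\bi B_\bj}{h_\bi h_\bj}.
\]

\begin{lem}\label{lem-trans}
There are $r\ge1$ and $c>0$ such that $\max_{|\beta|\le r}\|\partial^\beta\Delta_{\bi,\bj}(x)\|\ge c$ for all $x\in U'$ and all $\bi,\bj$ with $i_1\ne j_1$.
\end{lem}

\begin{proof}
Otherwise there are words $\bi^{(\nu)},\bj^{(\nu)}$ with different first letters, and points $x_\nu\in U'$, such that all derivatives of $\Delta_{\bi^{(\nu)},\bj^{(\nu)}}$ of order at most $\nu$ have norm less than $1/\nu$ at $x_\nu$. Pass to a subsequence along which $x_\nu\to x$, $\Phi_{\bi^{(\nu)}}\to\Phi$ and $\Phi_{\bj^{(\nu)}}\to\Psi$. Then $\Delta_{\bi^{(\nu)},\bj^{(\nu)}}$ converges locally uniformly on $U$ to a holomorphic map, all of whose derivatives vanish at $x$. So $\Phi=\Psi$ on $U$, contrary to Lemma~\ref{lem-nondeg}.
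\end{proof}

\subsection{Proof of Theorem~\ref{thm-dom}}
Let $\varrho$ be the Fubini--Study metric on $\mathbb P(\End W)$. We consider the following property of $x\in\Dk_k^0$: there is $c\in(0,1)$ such that
\begin{equation}\label{eq-sep}
\varrho(\Phi_\bi(x),\Phi_\bj(x))\ge c^n\quad\text{for all $n\ge1$ and }\bi,\bj\in\Lam^n\text{ with }i_1\ne j_1.
\end{equation}

First we show that \eqref{eq-sep} holds for real $x\in\Dk_k^0$ outside a set of codimension at least one in $M_d(\R)^m=\R^D$, where $D=d^2m$. Countably many sets $U'$ as above cover $\Dk_k^0$, so we may fix one of them. Let $\Pk_n$ consist of the polynomials $h_\bi h_\bj$ and the nonzero entries of $h_\bj B_\bi-h_\bi B_\bj$, for $\bi,\bj\in\Lam^n$. There are $e^{O(n)}$ of them, of degree at most $2kn$.

By Lemma~\ref{lem-cover}, every real $x\in U'$ outside a set of codimension at least one is $e^{-Kn}$-regular for all $P\in\Pk_n$, $n\ge1$, with some $K$. Lemma~\ref{lem-reg} then shows that, on the polydisc of radius $e^{-Kn}/(4D)$ about $x$, each entry of $\Delta_{\bi,\bj}$ is holomorphic and bounded by three times its absolute value at $x$. By Cauchy's estimates,
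\[
\max_{|\beta|\le r}\|\partial^\beta\Delta_{\bi,\bj}(x)\|\le Ce^{rKn}\|\Delta_{\bi,\bj}(x)\|.
\]
Lemma~\ref{lem-trans} gives $\|\Delta_{\bi,\bj}(x)\|\ge c'e^{-rKn}$ when $i_1\ne j_1$. This implies \eqref{eq-sep}, since $\varrho$ is comparable to the norm distance on compact subsets of an affine chart.

Next, both $\Dk_k^0$ and the maps $\Phi_\bi$ are invariant under $(z_i)\mapsto(c_iz_i)$, with $c_i>0$. Let $E$ be the set of tuples in $SL_d(\R)^m\cap\Dk_k^0$ for which \eqref{eq-sep} fails. Then it fails on a diffeomorphic image of $E\times(0,\infty)^m$, whence $\dim_HE+m\le D-1$. So the exceptional set has codimension at least one in $SL_d(\R)^m$ as well.

Finally, let $\Ak$ be a tuple of invertible matrices satisfying \eqref{eq-sep}. For $\bi,\bj\in\Lam^n$ we have $\|B_\bi(\Ak)\|\ge e^{-Cn}$, and hence
\[
\varrho(\Phi_\bi(\Ak),\Phi_\bj(\Ak))\le C\,\frac{\|B_\bi(\Ak)-B_\bj(\Ak)\|}{\|B_\bi(\Ak)\|}\le e^{C'n}\|A_\bi-A_\bj\|.
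\]
This gives an exponential lower bound when $i_1\ne j_1$. For arbitrary distinct $\bi,\bj\in\Lam^n$ we cancel the common prefix, as in \cite{ST}. Write $\bi=\bu\bi'$ and $\bj=\bu\bj'$ with $i'_1\ne j'_1$. Then
\[
\|A_\bi-A_\bj\|\ge\|A_\bu^{-1}\|^{-1}\|A_{\bi'}-A_{\bj'}\|\ge e^{-C''n}.
\]
Thus $\Ak$ is strongly Diophantine. \qed

\section{Appendix: proof of Proposition~\ref{prop-ex}}

Since $GL_d(\C)$ is connected, every component of $\Dk_k$ is invariant under simultaneous conjugation.

\subsection{Convex cones}
We complexify $\Sigma$ as in Rugh \cite{Ru}, setting
\[
\Ck=\{\lambda(u+\sqrt{-1}\,v):\ \lambda\in\C,\ |\lambda|=1,\ u,v\in\Sigma\}.
\]
Let $\eta$ be a real linear form which is positive on $\Sigma\setminus\{0\}$. Then $\eta$ has no zero on $\Ck\setminus\{0\}$, so $\Ck$ is a complex cone. Every nonzero element of $\Ck$ is a complex multiple of some $u+\sqrt{-1}\,v$ with both $u,v\in\Sigma\setminus\{0\}$, since $u$ is a multiple of $u+\sqrt{-1}\,u$. Hence a real matrix which maps $\Sigma\setminus\{0\}$ into $\intr\Sigma$ also maps $\Ck\setminus\{0\}$ into $\intr\Ck$.

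Such matrices form a convex set. It contains the projection $A_0=\eta(\cdot)u_0$, where $u_0\in\intr\Sigma$ and $\eta(u_0)=1$. So a segment in $\Dk_1$ joins $\Ak$ to $(A_0,\ldots,A_0)$, which is conjugate to $(p_1,\ldots,p_1)$. This proves (i).

\subsection{Hermitian cones}
After a conjugation, $q(v)=\|v'\|^2-\|v''\|^2$ for $v=(v',v'')\in\C^k\oplus\C^{d-k}$. For a linear map $T:\C^{d-k}\to\C^k$, define $\varphi_T\in W^*$ by
\[
\varphi_T(v_1\wedge\cdots\wedge v_k)=\det(v_1'-Tv_1'',\ldots,v_k'-Tv_k'').
\]
The $k\times k$ minors of $(I_k,-T)$ are linearly independent polynomials in $T$. So, for $\omega\ne0$, the polynomial $T\mapsto\varphi_T(\omega)$ is not identically zero.

Let $\Ck$ consist of $0$ and all $\omega$ such that $\varphi_T(\omega)\ne0$ whenever $\|T\|<1$. This set is closed, by Hurwitz's theorem, and it meets $\ker\varphi_0$ only at $0$. Its interior contains every $\omega$ such that $\varphi_T(\omega)\ne0$ whenever $\|T\|\le1$, for instance $e_1\wedge\cdots\wedge e_k$. Thus $\Ck$ is a complex cone.

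Let $A$ satisfy the condition in (ii), and let $\|T\|\le1$. Put $\psi(v)=(Av)'-T(Av)''$. If $\psi(v)=0$, then $q(Av)\le0$, so $v=0$ or $q(v)<0$. As $\dim\ker\psi\ge d-k$, the kernel is a graph $\{v'=T_1v''\}$ with $\|T_1\|<1$. Therefore $\varphi_T\circ\wedge^kA$ is a nonzero multiple of $\varphi_{T_1}$. It follows that $(\wedge^kA)(\Ck\setminus\{0\})\subset\intr\Ck$. So all tuples as in (ii), including $(p_k,\ldots,p_k)$, lie in $\Dk_k$.

Put $D_s=\diag(I_k,sI_{d-k})$. The tuples $(D_sA_iD_s)$, $0\le s\le1$, satisfy (ii). At $s=0$ they have the form $(\diag(P_i,0))$ with $P_i\in GL_k(\C)$. All tuples of this form satisfy (ii), and $GL_k(\C)$ is connected. Hence $\Ak\in\Dk_k^0$.

\subsection{Multicones in $\RP^1$}
For an interval $J\subset\RP^1$, let $D(J)\subset\mathbb{CP}^1$ be the closed disc which meets $\RP^1$ in $\overline J$ and whose boundary is orthogonal to $\RP^1$. For $A\in SL_2(\R)$ we have $AD(J)=D(AJ)$, and $A\overline J\subset J'$ implies $AD(J)\subset\intr D(J')$. The union of the discs $D(J)$, over the components $J$ of $U$, omits the points of $\RP^1\setminus\overline U$. This set is nonempty, since $A_i\overline U\subset U\ne\RP^1$. So the union defines a strictly invariant complex cone, and $\Ak\in\Dk_1$.

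The group $SL_2(\R)$ preserves the Hermitian form $q(v)=\operatorname{Im}(v_1\overline{v_2})$, of signature $(1,1)$. Choose coordinates in which $q=|v'|^2-|v''|^2$. For $0\le s<1$, the tuple $(D_sA_i)$ satisfies (ii), and so lies in $\Dk_1^0$. It tends to $\Ak$ as $s\to1$. Since $\Ak$ lies in the open set $\Dk_1$, we conclude that $\Ak\in\Dk_1^0$. This proves (iii). \qed

\end{document}
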